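\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\vr}{\varrho}
\newcommand{\rr}{\mathfrak r}
\newcommand{\uu}{\mathfrak u}
\newcommand{\vv}{\mathfrak v}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hu}{\widehat u}
\newcommand{\hv}{\widehat v}
\newcommand{\cu}{\check u}
\newcommand{\bS}{\mathbb S}
\newcommand{\bE}{\mathbb E}
\newcommand{\bT}{\mathbb T}
\newcommand{\bI}{\mathbb I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\Gin}{\Gamma^{\rm in}}
\newcommand{\Gout}{\Gamma^{\rm out}}
\newcommand{\ep}{\varepsilon}
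\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\jmp}{jmp}

\title{Convergence of a finite element/finite volume scheme to weak solutions of the compressible Navier--Stokes equations with inflow and outflow for $\gamma>5/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kwon and Novotn\'y proved that a variant of Karper's scheme converges to a weak solution of the barotropic Navier--Stokes system with inflow and outflow, provided the adiabatic coefficient satisfies $\gamma>3$ and the time step equals the mesh size $h$. We prove convergence of the same scheme for all $\gamma>3/2$, with or without its artificial pressure, and with no relation between the time step and $h$. If the artificial pressure is $h^\beta\vr^2$ with $0<\beta<1/3$, convergence holds for all $\gamma>5/4$, a range which contains air. For $\gamma\le 3/2$ the limit satisfies the usual energy inequality under a sign condition on the symmetric gradient of the boundary velocity field, and an exponentially weighted one in general.

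There are two main tools. A truncation of the potential of the momentum neutralizes the numerical dissipation in the renormalized continuity equation. A determinant estimate for the time integral of the momentum flux excludes concentration of the kinetic energy inside the domain.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded polyhedral Lipschitz domain with outer normal $n$, and let $Q_T=(0,T)\times\Omega$. The density $\rr$ and the velocity $\uu$ of a viscous barotropic gas obey
\begin{equation}\label{NS}
\begin{gathered}
\partial_t\rr+\dv(\rr\uu)=0,\qquad
\partial_t(\rr\uu)+\dv(\rr\uu\otimes\uu)+\nabla p(\rr)=\dv\bS(\nabla\uu),\\
\bS(\nabla\uu)=\mu\nabla\uu+(\mu+\lambda)\dv\uu\,\bI,\qquad \mu>0,\quad \lambda+\tfrac23\mu>0 .
\end{gathered}
\end{equation}
We prescribe
\begin{equation}\label{ibc}
\rr(0)=\rr_0,\quad \uu(0)=\uu_0,\quad \uu|_{\partial\Omega}=\uu_B,\quad \rr|_{\Gin}=\rr_B,
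\end{equation}
with
\begin{equation}\label{data}
0<\rr_0\in C(\Ov\Omega),\quad \uu_0\in C(\Ov\Omega),\quad 0<\rr_B\in C^1(\Ov\Omega),\quad \uu_B\in C^2_c(\R^3).
\end{equation}
Here $\Gin$ and $\Gout$ consist of the points of the open faces of $\Omega$ where $\uu_B\cdot n<0$ and $\uu_B\cdot n>0$, respectively. The pressure and its Helmholtz function satisfy
\begin{equation}\label{pres}
p\in C^1[0,\infty),\quad p(0)=0,\quad \underline p\,\vr^{\gamma-1}\le p'(\vr)\le\Ov p\,(1+\vr^{\gamma-1}),\qquad
H(\vr)=\vr\int_1^\vr\frac{p(y)}{y^2}\,dy,
\end{equation}
where $\underline p>0$. The model case is $p=a\vr^\gamma$, with $\gamma=5/3$ for a monatomic gas and $\gamma=7/5$ for air.

We ask for which $\gamma$ a fully discrete scheme converges to a weak solution, when nothing is assumed about the numerical solutions.

On the continuous level, weak solutions were constructed by Lions \cite{Li} and, for $\gamma>3/2$, by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. Chang, Jin and Novotn\'y \cite{CJN} treated inflow and outflow in the same range. Two recent preprints go below $3/2$. Hong, Peng and Zhu \cite{HPZ} obtain $\gamma>4/3$ on the torus, and state in a remark that this extends to smooth bounded domains. Liu and Zhang \cite{LZ} obtain $\gamma>9/8$ on $\R^3$.

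On the discrete level, Karper \cite{Ka} proved convergence for $\gamma>3$ and no-slip conditions; see also \cite{FKP}. Kwon and Novotn\'y adapted his scheme to inflow and outflow in \cite{KN1}, and proved its convergence for $\gamma>3$ in \cite{KN}. That paper is our starting point, and it leaves $\gamma\le3$ open even for no-slip conditions. The results we know for smaller $\gamma$ are of a different kind. They concern measure-valued or dissipative limits \cite{FL,KN1}, or the stationary problem, for which Perrin and Saleh \cite{PS} reach $\gamma>3/2$. The recent theorem \cite{FLSY} for the Navier--Stokes--Fourier system assumes that the numerical solutions are uniformly bounded.

We prove convergence of the scheme of \cite{KN} for $\gamma>5/4$. The steps are as follows.
\begin{enumerate}
\item The scheme is rewritten as an exact system of partial differential equations. The remainder in the momentum equation is the divergence of a tensor which is small in $L^1$.
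\item For $\gamma\le3/2$ we bound the momentum locally in $L^2(0,T;H^{-1+\alpha})$ for some $\alpha>0$. This criterion, its use through a commutator, and the plan of deriving it from a determinant estimate and the momentum equation are due to Liu and Zhang \cite{LZ}. Determinant estimates for positive tensors, including bilinear ones with homogeneous kernels, go back to Serre \cite{Se1,Se2}. The elementary version proved here gives a smaller range than \cite{LZ}, but it is local and tolerates the numerical remainder.
\item The main obstacle below $\gamma=3$ is the numerical dissipation. For a nonlinear function $b$, the equation for $b(\vr)$ contains a term which is merely bounded in $L^1$. The usual test function $\nabla\Delta^{-1}b(\vr)$ pairs this term with the potential $\psi=\Delta^{-1}\dv(\vr u)$, which is unbounded. We work with bounded functions of $\psi$ instead, and show separately that little pressure sits where $\psi$ is large. This yields equi-integrability of the pressure and the effective viscous flux identity of Lions. Truncation is used against $L^1$ terms in a similar spirit in \cite{BM,CDM}.
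\item Oscillations of the density are removed by Feireisl's method \cite{Fe}, in the Young measure form used in \cite{LZ}. The inflow boundary is handled by a convexity argument in a boundary layer.
\end{enumerate}

Sections \ref{S2} and \ref{S3} describe the scheme and state the result, Theorem \ref{T}. Sections \ref{S4} and \ref{S5} contain the energy estimates and the consistency. Sections \ref{S6} and \ref{S7} give the improved estimates, and Section \ref{S8} the passage to the limit. Auxiliary facts are in the Appendix.

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the discretization parameters, and $L^sX$ for $L^s(0,T;X)$. The spaces $H^s$ are taken over $\R^3$ unless a domain is shown. By $[g]_r$ we denote spatial convolution with a fixed radial mollifier at scale $r$; its profile is nonnegative, supported in the unit ball, and positive on the closed ball of radius $1/2$. We put $\cR=\nabla^2\Delta^{-1}$. A \emph{cut-off} is a function in $C_c^\infty(\Omega)$ with values in $[0,1]$.

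\subsection{Weak solutions}

\begin{Definition}\label{D}
A pair $(\rr,\uu)$ is a \emph{weak solution} of \eqref{NS}--\eqref{ibc} if the following holds.
\begin{enumerate}
\item We have $0\le\rr\in C_{\rm weak}([0,T];L^\gamma(\Omega))$, $\vv:=\uu-\uu_B\in L^2H^1_0(\Omega)$, $\rr|\uu|^2\in L^\infty L^1$, and $\rr\uu\in C_{\rm weak}([0,T];L^{2\gamma/(\gamma+1)}(\Omega))$. There is an outflow density, also written $\rr$, in $L^\gamma((0,T)\times\Gout;\uu_B\cdot n\,dS\,dt)$.
\item For all $\tau\in[0,T]$ and $\varphi\in C^1([0,T]\times\Ov\Omega)$, with $\rr(0)=\rr_0$,
\[
\Big[\int_\Omega\rr\varphi\Big]_0^\tau+\int_0^\tau\!\!\int_{\Gout}\rr\varphi\,\uu_B\cdot n+\int_0^\tau\!\!\int_{\Gin}\rr_B\varphi\,\uu_B\cdot n
=\int_0^\tau\!\!\int_\Omega\rr(\partial_t\varphi+\uu\cdot\nabla\varphi).
\]
\item For all $\tau\in[0,T]$ and $\phi\in C^1_c([0,T]\times\Omega;\R^3)$, with $(\rr\uu)(0)=\rr_0\uu_0$,
\[
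\Big[\int_\Omega\rr\uu\cdot\phi\Big]_0^\tau=\int_0^\tau\!\!\int_\Omega\rr\uu\cdot\partial_t\phi+\big(\rr\uu\otimes\uu+p(\rr)\bI-\bS(\nabla\uu)\big):\nabla\phi .
\]
\end{enumerate}
Put $\mathcal E=\int_\Omega\frac12\rr|\vv|^2+H(\rr)$, let $\mathcal E_0$ be its value for the initial data, and put
\[
\mathcal W=\int_\Omega\big(\bS(\nabla\uu):\nabla\vv+p(\rr)\dv\uu_B+\rr(\uu\cdot\nabla\uu_B)\cdot\vv\big)
+\int_{\Gout}H(\rr)\uu_B\cdot n+\int_{\Gin}H(\rr_B)\uu_B\cdot n .
\]
The solution satisfies the \emph{energy inequality with rate} $\Lambda\ge0$ if
\begin{equation}\label{EI}
e^{-\Lambda\tau}\mathcal E(\tau)+\int_0^\tau e^{-\Lambda t}(\mathcal W+\Lambda\mathcal E)\,dt\le\mathcal E_0\quad\text{for a.a. }\tau\in(0,T).
\end{equation}
For $\Lambda=0$ it is a \emph{bounded energy weak solution}, which is the notion used in \cite{KN}.
\end{Definition}

\section{Numerical setting}\label{S2}

\subsection{Mesh}
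We use conforming meshes of tetrahedra $K$ of diameter at most $h$, each containing a ball of radius $\gtrsim h$. Faces are denoted by $\sigma$, barycenters by $x_K$ and $x_\sigma$, and the normal to $\sigma$ pointing out of $K$ by $n_{\sigma,K}$. An interior face is written $\sigma=K|L$. As in \cite{KN}, the mesh \emph{fits the inflow and outflow boundaries}: the closures of $\Gin$ and $\Gout$ are unions of faces, called inflow and outflow faces.

\subsection{Finite elements}
Let $Q$ be the space of cellwise constant functions, and $\widehat g=\Pi^Qg$ the cell average. The Crouzeix--Raviart space $V$ consists of the cellwise affine functions whose face averages $v_\sigma$ agree on both sides of each interior face. Its subspace $V_0$ is defined by $v_\sigma=0$ on $\partial\Omega$. The projection $\Pi^V$ onto $V$ preserves face averages. The operators $\nabla_h$ and $\dv_h$ act cell by cell.

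On a cell $K$ we put
\[
z(x)=\tfrac13(x-x_K),\qquad \jmp g=\max_{\sigma=K|L}|g_L-g_K|\quad(g\in Q),
\]
and we let $g^*$ be the maximum of $|g|$ over $K$ and the cells sharing a face with $K$. For cellwise affine $g$ we have $\|g^*\|_{L^s}\lesssim\|g\|_{L^s}$.

\subsection{Convective terms}
The discrete data are $\vr^0=\Pi^Q\rr_0$, $u^0=\Pi^V\uu_0$, $\vr_B=\Pi^Q\rr_B$ and $u_B=\Pi^V\uu_B$. Let $\vr\in Q$ and $u=v+u_B\in V^3$. For a face $\sigma$ of $K$ put $w=u_\sigma\cdot n_{\sigma,K}$.

If $\sigma=K|L$, the outer values are $\vr^+=\vr_L$ and $\hv^+=\hv_L$, and we put $\kappa=h^\omega$. On a boundary face we put $\kappa=0$ and $\hv^+=\hv_K$; there $\vr^+=\vr_B|_K$ if $\sigma$ is an inflow face, and $\vr^+=\vr_K$ otherwise. The upwind value $g^{\rm up}$ is $g_K$ if $w\ge0$, and $g^+$ if $w<0$. The fluxes are
\[
J_{\sigma,K}=\vr^{\rm up}w-\kappa(\vr^+-\vr_K),\qquad
G_{\sigma,K}=\vr^{\rm up}\hv^{\rm up}w-\kappa(\vr^+-\vr_K)\frac{\hv^++\hv_K}2 .
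\]
A flux $F$ is \emph{conservative} if $F_{\sigma,L}=-F_{\sigma,K}$ for $\sigma=K|L$; both $J$ and $G$ are. We write $(\Dv_hF)_K=|K|^{-1}\sum_\sigma|\sigma|F_{\sigma,K}$.

\subsection{Time discretization}
Let $t_k=k\Delta t$ and $T=t_N$. Given $g^0,\dots,g^N$, we put on $(t_{k-1},t_k]$
\[
g=g^k,\qquad g^\leftarrow=g^{k-1},\qquad D_tg=(g^k-g^{k-1})/\Delta t .
\]
The continuous piecewise affine interpolant is $\widetilde g$, so that $\partial_t\widetilde g=D_tg$. Suprema in time include $k=0$.

\section{Numerical scheme, main result}\label{S3}

\subsection{Numerical scheme}
Let $\delta\ge0$, $p_h(\vr)=p(\vr)+\delta\vr^2$ and $H_h(\vr)=H(\vr)+\delta\vr^2$. For $k=1,\dots,N$ we look for $0<\vr^k\in Q$ and $u^k=v^k+u_B$ with $v^k\in V_0^3$ such that
\begin{gather}
D_t\vr+\Dv_hJ=0,\label{N1}\\
\int_\Omega\big(D_t(\vr\hv)+\Dv_hG+\vr\hu\cdot\nabla_hu_B\big)\cdot\widehat\phi+\int_\Omega\big(\bS(\nabla_hu)-p_h(\vr)\bI\big):\nabla_h\phi=0\label{N2}
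\end{gather}
for all $\phi\in V_0^3$. Here $v^0=u^0-u_B$, and the fluxes are evaluated at level $k$. For $\delta=h^\beta$ this is the scheme of \cite[Section 3.1]{KN}, written cell by cell.

\subsection{Main result}

\begin{Theorem}\label{T}
Assume \eqref{data} and \eqref{pres}, and let $0<\omega<1$. Let $(h,\Delta t,\delta)$ run through a sequence tending to $(0,0,0)$, with meshes as in Section \ref{S2}. Suppose that either
\begin{enumerate}
\item[\rm(A)] $\gamma>3/2$ and $\delta\ge0$, or
\item[\rm(B)] $5/4<\gamma\le3/2$ and $\delta\ge h^\beta$ for a fixed $\beta\in(0,1/3)$.
\end{enumerate}
Then \eqref{N1}--\eqref{N2} is solvable for small $h$ and $\Delta t$. Every sequence of solutions has a subsequence such that
\begin{gather*}
v\rightharpoonup\vv\ \text{ in }L^2L^6(\Omega),\qquad \nabla_hv\rightharpoonup\nabla\vv\ \text{ in }L^2(Q_T),\\
\vr\to\rr\ \text{ in }L^\gamma((0,T)\times O),\qquad \sqrt\vr\,\hu\to\sqrt\rr\,\uu\ \text{ in }L^2((0,T)\times O)
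\end{gather*}
for all $O\Subset\Omega$, where $(\rr,\uu=\vv+\uu_B)$ is a weak solution.

In case {\rm(A)} one may take $O=\Omega$, and the limit is a bounded energy weak solution.

In case {\rm(B)} the limit satisfies \eqref{EI} with $\Lambda=c_p\lambda_B$. Here $c_p$ depends only on $p$, and $\lambda_B\ge0$ is the least number such that $\frac12(\nabla\uu_B+\nabla\uu_B^T)\ge-\lambda_B\bI$ on $\partial\Omega$.
\end{Theorem}

\begin{Remark}
\begin{enumerate}
\item The theorem of \cite{KN} requires $\gamma>3$, $\Delta t=h$, further restrictions on $\beta$ and $\omega$, and continuity of $\uu_B\cdot n$ across edges. Case (A) contains all these parameter choices. In its range, \cite{KN} obtains convergence of the density in $L^s$ for $s<\gamma+1$; we do not pursue exponents above $\gamma$.
\item We have $\lambda_B=0$ for no-slip and for constant boundary velocities. The same holds for normal profiles compactly supported in the faces, if they are suitably extended. On a face $\{x_3=0\}$, extend $g(x')e_3$ by $g\,e_3-x_3\nabla'g$ and cut off in $x_3$.
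\item To our knowledge, for $\gamma\le3/2$ even the existence of weak solutions is new with inflow and outflow, or in polyhedral domains.
\item We do not reach all $\gamma>1$, nor the exponent $9/8$ obtained on $\R^3$ in \cite{LZ}. In case (B) we also do not exclude concentration of energy on $\partial\Omega$. This is the only reason for the rate $\Lambda$.
\end{enumerate}
\end{Remark}

From now on, ``$h\to0$'' refers to the sequence in Theorem \ref{T}, and $m:=\vr\hu$. The letters $\alpha>0$ and $q>1$ denote exponents close to $0$ and $1$, which may be decreased finitely many times. We always keep $3(1-1/q)\le\alpha/2$.

\section{Energy balance and uniform estimates}\label{S4}

For $b\in C^2(0,\infty)$ let $E_b(x|y)=b(x)-b(y)-b'(y)(x-y)$. With $a=\max\{-w,0\}+\kappa$ put
\begin{gather*}
J^b_{\sigma,K}=b(\vr_K)w-a\big(b(\vr^+)-b(\vr_K)\big),\\
\cD_b|_K=\frac{E_b(\vr_K^\leftarrow|\vr_K)}{\Delta t}+\frac1{|K|}\sum_\sigma|\sigma|\,a\,E_b(\vr^+|\vr_K).
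\end{gather*}
The flux $J^b$ is conservative, equals $b(\vr^+)w$ on boundary faces, and equals $J$ for $b={\rm id}$. Multiplying \eqref{N1} by $b'(\vr)$ and using $\Dv_hw=\dv_hu$, we get the renormalized equation
\begin{equation}\label{ren}
D_tb(\vr)+\Dv_hJ^b+\big(\vr b'(\vr)-b(\vr)\big)\dv_hu+\cD_b=0 .
\end{equation}
Note that $|\cD_b|\le\cD_B$ whenever $|b''|\le B''$. The next lemma is essentially in \cite{KN1}.

\begin{Lemma}\label{Len}
For small $h$ and $\Delta t$ the scheme has a solution. With $e_h=\frac12\vr|\hv|^2+H_h(\vr)$, every solution satisfies
\begin{multline}\label{en}
D_t\int_\Omega e_h+\int_\Omega\big(\bS(\nabla_hu):\nabla_hv+p_h(\vr)\dv_hu_B+\vr(\hu\cdot\nabla_hu_B)\cdot\hv\big)\\
+\sum_{\sigma\subset\partial\Omega}|\sigma|H_h(\vr^+)w+\int_\Omega\cD_{H_h}\le Ch\|\nabla_hv\|_{L^2}^2 .
\end{multline}
\end{Lemma}

\begin{proof}
Take $\phi=v$ in \eqref{N2}. Subtract the integral of \eqref{N1} times $\frac12|\hv|^2$, and add the integral of \eqref{ren} with $b=H_h$. The time differences give $D_t\int e_h$ and the nonnegative term $\int\vr^\leftarrow|\hv-\hv^\leftarrow|^2/(2\Delta t)$. On an interior face the terms with $\kappa$ cancel, and the upwind terms leave $\frac12|\sigma|\vr^{\rm up}|w||\hv^+-\hv_K|^2\ge0$. A boundary face leaves $\frac12|\sigma|\vr^+w|\hv_K|^2$, which is negative only on inflow faces. There $v_\sigma=0$ gives $|\hv_K|\lesssim h|\nabla_hv|$, and \eqref{en} follows.

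For existence, fix level $k-1$ and $v\in V_0^3$. Then \eqref{N1}, multiplied by $|K|$, is a linear system for $\vr$ with positive right-hand side, nonpositive off-diagonal entries and positive column sums. So it has a unique solution, which is positive and continuous in $v$. By the computation above, the residual of \eqref{N2} at $\phi=v$ is at least the left side of \eqref{en} minus the right side. Since $p_h\lesssim H_h+C$, this is at least $c\|\nabla_hv\|^2_{L^2}-C_k$ for small $h$ and $\Delta t$. Brouwer's theorem gives a zero of the residual.
\end{proof}

We call $b\in C^2[0,\infty)$ \emph{admissible} if $|b(y)|+(1+y)|b'(y)|+(1+y)^2|b''(y)|$ is bounded. We often write $b$ for $b(\vr)$ and $p_h$ for $p_h(\vr)$.

\begin{Lemma}\label{Lest}
The solutions satisfy
\begin{gather}
\|\vr^\gamma+\delta\vr^2+\vr|\hu|^2\|_{L^\infty L^1}+\|\nabla_hu\|_{L^2L^2}+\|u\|_{L^2L^6}+\int_0^T\!\!\int_{\Gout}\vr^\gamma\uu_B\cdot n+\|\cD_{H_h}\|_{L^1(Q_T)}\lesssim1,\label{e1}\\
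\|\cD_b\|_{L^1(Q_T)}\lesssim\sup_{y>0}\frac{|b''(y)|}{y^{-1}+y^{\gamma-2}},\label{e2}\\
\|\vr\|_{L^\infty(Q_T)}\lesssim h^{-2+2\alpha},\qquad\|\vr\|_{L^\infty L^2}+\|m\|_{L^\infty L^2}\lesssim h^{-1+\alpha}.\label{e3}
\end{gather}
For each admissible $b$,
\begin{equation}\label{e4}
\|\jmp b(\vr)\|^2_{L^2(Q_T)}\lesssim h^{1-\omega},\qquad\|b(\vr)-b(\vr^\leftarrow)\|^2_{L^2(Q_T)}\lesssim\Delta t .
\end{equation}
\end{Lemma}

\begin{proof}
Gronwall's lemma applied to \eqref{en}, together with \eqref{A1}, gives \eqref{e1}.

For $B(y)=y\log\frac y{1+y}$, both $B$ and $yB'-B$ are bounded. Integrating \eqref{ren} therefore bounds $\cD_B$ in $L^1$. Since $B''=y^{-1}(1+y)^{-2}$ and $H''=p'/y$, we have $H''+B''\gtrsim y^{-1}+y^{\gamma-2}$. This gives \eqref{e2}.

The inverse estimate gives $\vr\lesssim h^{-3/\gamma}$ in case (A), and $\vr\lesssim h^{-3/2}\delta^{-1/2}\le h^{-5/3}$ in case (B). Also $\int\vr^2+|m|^2\lesssim\|\vr\|_{L^\infty}$. This proves \eqref{e3}.

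Finally, for admissible $b$ and $b_0(y)=y\log y$,
\[
|b(x)-b(y)|^2\lesssim\frac{(x-y)^2}{\max\{x,y\}}\le2E_{b_0}(x|y).
\]
So \eqref{e4} follows from \eqref{e2} for $b_0$, because $a\ge h^\omega$ on interior faces.
\end{proof}

In particular, $m$ is bounded in $L^\infty L^{2\gamma/(\gamma+1)}$. Extend $v$ by zero, and put
\[
\cu=[v]_h+\uu_B,\qquad \fg=h\big(1+(\nabla_hu)^*\big)+|\hu-\cu|,\qquad U=1+u^* .
\]
On $K$, the function $\fg$ bounds, up to a constant, the differences between $\hu_K$ and the neighboring values $\hu_L$, $u_\sigma$. The same is true for $v$ and $u_B$. By \eqref{e1} and \eqref{A1},
\begin{equation}\label{e5}
\|\cu\|_{L^2H^1}+\|U\|_{L^2L^6}\lesssim1,\qquad\|\fg\|_{L^2(Q_T)}\lesssim h,\qquad a\lesssim U\lesssim1+|\cu|+\fg .
\end{equation}
H\"older's inequality, the inverse estimate and \eqref{e3} then give
\begin{equation}\label{e6}
\big\|(1+\vr+|m|)^*\fg\big\|_{L^2L^q}\lesssim h^{\alpha-3(1-1/q)}\le h^{\alpha/2}.
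\end{equation}

\section{Consistency}\label{S5}

Put $P=\Pi^Q\Pi^V$. Thus $(P\varphi)_K$ is the mean of the four face averages $\varphi_\sigma$. To a flux $F$ we associate the cellwise constant field
\[
\mathbf F|_K=\frac1{|K|}\sum_\sigma|\sigma|F_{\sigma,K}\,(x_\sigma-x_K),
\]
with a tensor product if $F$ is vector valued.

\begin{Lemma}\label{Lrep}
Let $g\in Q$, let $F$ be conservative, and let $\varphi\in W^{1,1}(\Omega)$. Then
\begin{equation}\label{rep}
\int_\Omega gP\varphi=\int_\Omega g(\varphi+z\cdot\nabla\varphi),\qquad
\int_\Omega\Dv_hF\;P\varphi=-\int_\Omega\mathbf F\cdot\nabla\varphi+\sum_{\sigma\subset\partial\Omega}|\sigma|F_{\sigma,K}\varphi_\sigma .
\end{equation}
If $|F_{\sigma,K}-c\cdot n_{\sigma,K}|\le\ep$ on all faces of $K$ for some constant $c$, then $|\mathbf F-c|+h|\Dv_hF|\lesssim\ep$ on $K$.
\end{Lemma}

\begin{proof}
Apply the divergence theorem to $(x-x_K)\varphi$. Since $|\sigma|(x_\sigma-x_K)\cdot n_{\sigma,K}=\frac34|K|$, this gives the first identity. The gradient of $\Pi^V\varphi$ on $K$ is the mean of $\nabla\varphi$, so
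\[
\varphi_\sigma-(P\varphi)_K=(x_\sigma-x_K)\cdot\widehat{\nabla\varphi}.
\]
Multiply by $|\sigma|F_{\sigma,K}$ and sum to get the second identity. The last claim follows from $\sum_\sigma|\sigma|n_{\sigma,K}=0$ and $\sum_\sigma|\sigma|(x_\sigma-x_K)\otimes n_{\sigma,K}=|K|\bI$.
\end{proof}

All remainders will be measured by
\[
\ep_h=h^{1/2}+h\|1+\vr+|m|\|_{L^2(Q_T)}+h^2\|1+\vr\|_{L^\infty(Q_T)},
\]
which tends to zero by \eqref{e3}. In case (B) we have
\[
\|m\|_{L^2L^2}\le\|\vr\|_{L^\infty L^3}\|\hu\|_{L^2L^6}\lesssim(h\delta)^{-1/2},\qquad \vr\lesssim h^{-3/2}\delta^{-1/2},
\]
and therefore
\begin{equation}\label{rh}
\ep_h\lesssim(h/\delta)^{1/2}\le r_h:=h^{(1-\beta)/2}.
\end{equation}

For a face $\sigma$ of $K$ let $\vr^\sharp=\max\{\vr_K,\vr^+\}$. Let $u^\sharp$ be the value of $\hu$ in a cell where this maximum is attained, with $u^\sharp=\hu_K$ on boundary faces. We claim that
\begin{equation}\label{jump}
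\Big\|\max_\sigma a\,|\vr^+-\vr_K|\,(1+|u^\sharp|)\Big\|_{L^1(Q_T)}\lesssim h^{1/2}.
\end{equation}
Let $\gamma_0=\min\{\gamma,3/2\}$ and $b(y)=y^{\gamma_0}$. Then $a|\vr^+-\vr_K|^2(\vr^\sharp)^{\gamma_0-2}\lesssim h\cD_b$, and $\cD_b$ is bounded in $L^1$ by \eqref{e2}. By the Cauchy--Schwarz inequality, it suffices to bound in $L^1(Q_T)$ the quantity
\[
a(\vr^\sharp)^{2-\gamma_0}(1+|u^\sharp|)^2\lesssim\big((\vr+\vr|\hu|^2)^*\big)^{2-\gamma_0}U^{2\gamma_0-1}+U^2 .
\]
The term $U^2$ accounts for inflow faces. H\"older's inequality does this, because $(2\gamma_0-1)/(\gamma_0-1)\le6$ and $2\gamma_0-1\le2$.

\subsection{Continuity equation}

\begin{Lemma}\label{Lc}
Let $b$ be admissible or $b={\rm id}$. For $\varphi\in W^{1,\infty}(\Omega)$,
\begin{equation}\label{cv}
\int_\Omega\big(D_tb+(\vr b'-b)\dv_hu+\cD_b\big)P\varphi-\int_\Omega\mathbf J^b\cdot\nabla\varphi+\sum_{\sigma\subset\partial\Omega}|\sigma|b(\vr^+)w\,\varphi_\sigma=0 .
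\end{equation}
Moreover,
\begin{equation}\label{eb}
|\mathbf J^b-b\hu|+h|\Dv_hJ^b|\lesssim\ep_b:=|b|\fg+\max_\sigma a|b(\vr^+)-b(\vr_K)|,\qquad\|\ep_b\|_{L^1(Q_T)}\lesssim\ep_h .
\end{equation}
\end{Lemma}

\begin{proof}
Apply Lemma \ref{Lrep} to \eqref{ren}, with $c=b\hu$. The $L^1$ bound follows from \eqref{e5} and \eqref{jump}, since $b$ is Lipschitz.
\end{proof}

\subsection{Momentum equation}

\begin{Lemma}\label{Lm}
There is a matrix field $\bE$ such that $\bT:=m\otimes\hu+p_h\bI-\bS(\nabla_hu)+\bE$ satisfies
\begin{equation}\label{mv}
\int_\Omega D_tm\cdot P\phi=\int_\Omega\bT:\nabla\phi\quad\text{for all }\phi\in W^{1,2}_0(\Omega;\R^3).
\end{equation}
In other words, $\partial_t\widetilde M+\dv\bT=0$ in $Q_T$, where $M:=m-\dv(m\otimes z)$. Moreover,
\begin{equation}\label{Eb}
\|\bE\|_{L^1(Q_T)}\lesssim\ep_h,\qquad|\bE|\lesssim(\vr|\hu|^2)^*+E'\quad\text{with }\|E'\|_{L^q(Q_T)}\lesssim1 .
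\end{equation}
\end{Lemma}

\begin{proof}
Since $u_{B,\sigma}-\hu_B=(x_\sigma-x_K)\cdot\nabla_hu_B$ on $K$, equation \eqref{N1} gives
\[
D_t(\vr\hu_B)+\Dv_h(Ju_{B,\sigma})=\mathbf J\cdot\nabla_hu_B .
\]
Test this with $P\phi$, and add \eqref{N2} tested with $\Pi^V\phi$. The pressure and the viscous stress are cellwise constant, so $\nabla_h\Pi^V\phi$ may be replaced by $\nabla\phi$. Put $F=G+Ju_{B,\sigma}$ and $f=(\mathbf J-m)\cdot\nabla_hu_B$, the latter extended by zero. By \eqref{rep} we obtain \eqref{mv} with
\[
\bE=\mathbf F-m\otimes\hu+f\otimes z-\nabla\Delta^{-1}f .
\]
We have $\|f\|_{L^1}\lesssim\ep_h$ by \eqref{eb}. Also $|f|\lesssim(1+\vr)^*U$ is bounded in $L^q$, as $\gamma>6/5$. The two terms with $f$ inherit these bounds.

The difference $F_{\sigma,K}-J_{\sigma,K}\hu_K$ is a sum of velocity differences multiplied by $\vr^{\rm up}w$ or by $\kappa(\vr^+-\vr_K)$. So it is $O(\vr^\sharp(1+|w|)\fg)$. Use also $|w|+|\hu_K|\lesssim|u^\sharp|+\fg$, and $|w|\lesssim1$ on boundary faces. This gives
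\[
|F_{\sigma,K}-m_K\,\hu_K\cdot n_{\sigma,K}|\lesssim a|\vr^+-\vr_K||u^\sharp|+(1+\vr+|m|)^*\fg+(1+\vr)^*\fg^2 .
\]
By Lemma \ref{Lrep}, \eqref{jump} and \eqref{e5}, it follows that $\|\mathbf F-m\otimes\hu\|_{L^1}\lesssim\ep_h$.

Directly from the definition of the fluxes,
\[
|\mathbf F|\lesssim(1+\vr+\vr|\hu|^2)^*+(1+\vr+|m|)^*\fg .
\]
With \eqref{e6} this gives the second part of \eqref{Eb}.
\end{proof}

\section{Improved estimates of momentum}\label{S6}

\begin{Lemma}\label{Lmom}
For every cut-off $\eta$,
\begin{equation}\label{mom}
\|\eta m\|_{L^{2+\alpha}H^{-1+\alpha}}+\|\eta\vr|\hu|^2\|_{L^q(Q_T)}+\|\eta\bE\|_{L^q(Q_T)}\lesssim1 .
\end{equation}
In case {\rm(A)} this also holds for $\eta=1_\Omega$.
\end{Lemma}

\begin{proof}
By \eqref{Eb}, only the first two terms need attention. In case (A), $m$ is bounded in $L^\infty L^s$ with $s=2\gamma/(\gamma+1)>6/5$. The claim follows from Sobolev's embedding and from $\vr|\hu|^2=|m||\hu|$.

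Consider case (B). Fix a cut-off $\xi$ equal to $1$ on the support of $\eta$. In Steps 1--4 we take $r_h\le r\le1/2$ and write
\[
\av g(x)=r^{-3}\int_{B(x,r)}g,\qquad L_r=\log(1/r).
\]

\emph{Step 1: The time-integrated equation.} Put
\[
A=\xi\int_0^T(m\otimes\hu+p_h\bI)\,dt,\qquad\pi=\xi\int_0^Tp_h\,dt .
\]
Then $A$ is symmetric and $A\ge\pi\bI\ge0$. Integrate \eqref{mv} over $(0,T)$ and multiply by $\xi$. We obtain on $\R^3$
\begin{equation}\label{stat}
\dv A=\dv(S_0+E_0)+f_0,\qquad\|A\|_{L^1}+\|S_0\|_{L^2}+\|f_0\|_{L^1}\lesssim1,\quad\|E_0\|_{L^1}\lesssim r_h,
\end{equation}
with all fields supported in $\Omega$. Here $S_0$ is the viscous term. The field $E_0$ comes from $\bE$ and $(m^N-m^0)\otimes z$, and is estimated by \eqref{rh}. The field $f_0$ contains $\xi(m^0-m^N)$ and the terms with $\nabla\xi$.

Test \eqref{stat} with $(x-x_0)(R^2+|x-x_0|^2)^{-1/2}$. This field is bounded by $1$. Its gradient is nonnegative, is $\gtrsim R^{-1}\bI$ on $B(x_0,R)$, and is $O((R+|x-x_0|)^{-1})$. Hence
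\begin{equation}\label{morrey}
\int_{B(x_0,R)}\tr A\lesssim R\qquad\text{for all }x_0\in\R^3,\ R\ge r_h .
\end{equation}

\emph{Step 2: Upper bound for a determinant.} Let $A_1,S_1,E_1,f_1$ be the mollifications of $A,S_0,E_0,f_0$ at scale $6r$. Put $R_1=S_1+E_1$ and $D=A_1-R_1$, so that $\dv D=f_1$.

For a unit vector $e$, let $g^e$ be the function on the plane $e^\perp$ obtained by integrating $g$ along lines parallel to $e$. For vectors and matrices we keep only the components in $e^\perp$. Then $\dv D^e=f_1^e$ in this plane.

For $X,Y\in C_c^\infty(\R^2;\R^2)$, Plancherel's theorem gives
\[
\int X\wedge Y=\int(\nabla\Delta^{-1}\dv X)\wedge Y+\int X\wedge(\nabla\Delta^{-1}\dv Y).
\]
Apply this to the rows of $D^e$. Since $|\det A_1^e-\det D^e|\lesssim|R_1^e|(|A_1^e|+|R_1^e|)$, we get, with $g=|A_1|+|R_1|$,
\[
\int\det A_1^e\lesssim\int|R_1|^e\,g^e+\iint\frac{|f_1|^e(y)\,g^e(y')}{|y-y'|}\,dy\,dy' .
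\]
Now integrate over $e\in S^2$. Use polar coordinates in the first term. In the second, use that the reciprocal length of the projection of $x$ onto $e^\perp$ has integral $2\pi^2/|x|$ over $S^2$. This yields
\begin{equation}\label{det1}
\int_{S^2}\!\int\det A_1^e\lesssim\iint\frac{|R_1(x)|\,g(x')}{|x-x'|^2}\,dx\,dx'+\iint\frac{|f_1(x)|\,g(x')}{|x-x'|}\,dx\,dx' .
\end{equation}

Let $\nu=|A_1|+|E_1|$. By \eqref{stat} and \eqref{morrey}, $\nu\lesssim r^{-2}$ and $\int_{B(x_0,R)}\nu\lesssim R$ for $R\ge r$. All supports lie in a fixed ball. Summing over dyadic shells, we find
\[
|x|^{-2}*\nu\lesssim r^{-1},\qquad|x|^{-1}*\nu\lesssim L_r,\qquad\big\||x|^{-2}*\nu\big\|_{L^2}^2=c\int\nu\,(|x|^{-1}*\nu)\lesssim L_r .
\]
Thus the first term in \eqref{det1} is
\[
\lesssim\|E_1\|_{L^1}r^{-1}+\|S_1\|_{L^2}L_r^{1/2}+\|S_1\|_{L^2}^2\lesssim L_r ,
\]
and the second is $\lesssim\|f_1\|_{L^1}(L_r+\|S_1\|_{L^2})\lesssim L_r$.

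\emph{Step 3: Lower bound for the determinant.} Partition $\R^3$ into cubes $C_i$ of side $r$ with centers $x_i$. Let $A^{(i)}$ and $\pi_i$ be the integrals of $A$ and $\pi$ over $B(x_i,2r)$. In the sense of symmetric matrices,
\[
A_1\gtrsim r^{-3}\sum_iA^{(i)}1_{C_i}.
\]
The function $1_{C_i}^e$ is $\gtrsim r$ on a disc of radius $r/4$. The determinant is monotone and superadditive on nonnegative $2\times2$ matrices. Hence
\[
\int\det A_1^e\gtrsim r^{-2}\sum_i\det\big(A^{(i)}|_{e^\perp}\big)\ge\tfrac12r^{-2}\sum_i\pi_i\tr\big(A^{(i)}|_{e^\perp}\big).
\]
The mean of $\tr(A^{(i)}|_{e^\perp})$ over $e$ is $\frac23\tr A^{(i)}$. By Step 2, $\sum_i\pi_i\tr A^{(i)}\lesssim r^2L_r$. Since $B(x,r)\subset B(x_i,2r)$ for $x\in C_i$, we conclude that
\begin{equation}\label{det}
\int\av\pi\av{\tr A}\,dx\lesssim r^{-1}L_r .
\end{equation}

\emph{Step 4: The momentum at scale $r$.} The initial momentum is bounded, and $h\le r$. Integrating \eqref{mv} in time therefore gives, for all $t$,
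\[
|[\eta M]_r(t,x)|\lesssim1+r^{-1}\Big\langle\tr A+\xi\int_0^T(|\nabla_hu|+|\bE|)\,dt\Big\rangle(x).
\]
The right side does not depend on $t$. By Jensen's inequality, $\int_0^T\av{\xi\vr}^\gamma dt\lesssim\av\pi$. By \eqref{morrey}, $\av\pi\lesssim r^{-2}$, and so $\|\av\pi\|_{L^2}\lesssim r^{-1}$. Together with \eqref{det} this gives
\begin{equation}\label{pm}
\int_0^T\!\!\int\av{\xi\vr}^\gamma\,|[\eta M]_r|\lesssim1+r^{-2}L_r+r^{-2}+r^{-3}r_h\lesssim r^{-2}L_r .
\end{equation}

Let $y=|[\eta m]_r|$ and $k=\av{\xi\vr|\hu|^2}$. Then $y^2\lesssim\av{\xi\vr}k$, $k\lesssim r^{-3}$ and $\int k\,dx\lesssim1$. Put $\theta=2/(2\gamma+1)$, so that $1-\theta/2=\gamma\theta$. Then
\[
y^2\lesssim y^\theta\big(\av{\xi\vr}k\big)^{1-\theta/2}\lesssim\big(\av{\xi\vr}^\gamma y\big)^\theta k^{1-\theta}r^{-3\theta/2}.
\]
On the set where $y\le2|[\eta M]_r|$ we apply H\"older's inequality and \eqref{pm}. On its complement $y\le2|[\eta\dv(m\otimes z)]_r|$, and the last function has $L^2L^2$ norm $\lesssim(h/r)\|m\|_{L^2L^2}\lesssim r_h/r\le1$. Therefore
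\begin{equation}\label{Xr}
r^2\|[\eta m]_r\|_{L^2L^2}^2\lesssim r^{2-7\theta/2}L_r+r^2=r^{\frac{4\gamma-5}{2\gamma+1}}L_r+r^2 .
\end{equation}
The first exponent is positive precisely when $\gamma>5/4$.

\emph{Step 5: Small scales.} For $r<r_h$ we use $\|m\|_{L^2L^{3/2}}\le\|\vr\|_{L^\infty L^2}\|\hu\|_{L^2L^6}\lesssim\delta^{-1/2}$. Young's inequality gives
\[
r^2\|[\eta m]_r\|^2_{L^2L^2}\lesssim r/\delta\le r^{(1-3\beta)/(1-\beta)},
\]
and this exponent is positive too. By Plancherel's theorem,
\[
\|g\|^2_{H^{-1+\alpha}}\lesssim\int_0^{1/2}r^{1-2\alpha}\|[g]_r\|_{L^2}^2\,dr .
\]
So $\eta m$ is bounded in $L^2H^{-1+\alpha}$ for small $\alpha$. Interpolation with the bound in $L^\infty L^1\subset L^\infty H^{-2}$ gives the first estimate in \eqref{mom}, with a smaller $\alpha$.

\emph{Step 6: The kinetic energy.} For $W\ge1$ let $g=\max\{|\hu|-W,0\}\,\hu/|\hu|$, a $1$-Lipschitz function of $\hu$. With $N(t)=1+\|\nabla_hv(t)\|_{L^2}$ we have
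\[
\|\jmp g\|_{L^2}\lesssim hN,\qquad\|g\|_{L^2}\lesssim\min\{N,N^3W^{-2}\}.
\]
By \eqref{A2} and interpolation,
\[
\|\xi[g]_h\|_{H^{1-\alpha}}+h^{\alpha-1}\|\eta(g-[g]_h)\|_{L^2}\lesssim\|g\|_{L^2}^\alpha N^{1-\alpha}\lesssim N^{1+2\alpha}W^{-2\alpha}.
\]
With \eqref{e3} we obtain
\[
\int_{\{|\hu|>2W\}}\eta\vr|\hu|^2\le2\int\eta m\cdot g\lesssim\big(1+\|\eta m\|_{H^{-1+\alpha}}\big)N^{1+2\alpha}W^{-2\alpha}.
\]
The left side is also $\lesssim1$. Take the geometric mean of the two bounds and integrate in time; the result is $\lesssim W^{-\alpha}$. Summing over dyadic $W$ bounds $\eta\vr|\hu|^{2+\alpha/2}$ in $L^1(Q_T)$. Since $\vr$ is bounded in $L^\gamma$, H\"older's inequality bounds $\eta\vr|\hu|^2$ in some $L^q$.
\end{proof}

\section{Improved estimates of density}\label{S7}

\subsection{The potential of the momentum}

Fix a cut-off $\eta$, and define on $\R^3$
\begin{gather*}
\psi=\Delta^{-1}\dv(\eta M)=\psi_0+h\zeta,\qquad\psi_0=\Delta^{-1}\dv(\eta m),\\
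\zeta=-\cR:(\eta m\otimes z/h)+\Delta^{-1}\dv\big(m\,(z/h)\cdot\nabla\eta\big).
\end{gather*}
Applying $\Delta^{-1}\dv(\eta\,\cdot)$ to the momentum equation gives
\begin{equation}\label{psi}
\partial_t\widetilde\psi+\eta p_h=R:=-\cR:\big(\eta(m\otimes\hu-\bS(\nabla_hu)+\bE)\big)+\Delta^{-1}\dv(\bT\nabla\eta).
\end{equation}
By \eqref{mom}, $R$ is bounded in $L^q((0,T)\times B)$ for every ball $B$. The functions $\psi$, $\psi_0$, $\nabla\psi_0$ and $\zeta$ are bounded in $L^\infty L^{2\gamma/(\gamma+1)}(B)$.

For $0<\ell<1$ let $\cH_\ell g=g-[g]_\ell$, and let $\cH_\infty$ be the identity. Put
\[
\cK_\ell=\cH_\ell\cR,\qquad\chi=\cH_\ell\psi,\qquad\chi_0=\cH_\ell\psi_0,\qquad Z=|\nabla\chi_0|+|\cH_\ell\zeta| .
\]

\begin{Lemma}\label{LZb}
Uniformly in $\ell$, we have $\|Z\|_{L^2(Q_T)}\lesssim h^{-1+\alpha}$ and $\|(1+|\cu|)Z\|_{L^q(Q_T)}\lesssim1$.
\end{Lemma}

\begin{proof}
The first bound follows from \eqref{e3}. The second term of $\zeta$ is bounded in $L^\infty L^{3/2}(B)$, so its contribution to the second bound is controlled by \eqref{e5}.

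The other terms have the form $\cK_\ell g$, where $g$ is a component of $\eta m$ or of $\eta m\otimes z/h$. Such $g$ are bounded in $L^{2+\alpha}H^{-1+\alpha}$. For $\eta m$ this is \eqref{mom}. The field $m\otimes z$ has zero mean on each cell, so \eqref{A3} and \eqref{e3} give
\[
\|\eta m\otimes z/h\|_{H^{-1+\alpha}}\lesssim h^{1-\alpha}\|m\|_{L^2}\lesssim1 .
\]
Now write $\cu\,\cK_\ell g=[\cu,\cK_\ell]g+\cK_\ell(\cu g)$. The commutator is bounded in $L^q$ by Lemma \ref{Lcom}. Finally, $|\cu g|\lesssim\eta\vr|\hu|^2+|m|\fg$ is bounded in $L^q$ by \eqref{mom} and \eqref{e6}.
\end{proof}

The next lemma is where the numerical dissipation is controlled.

\begin{Lemma}\label{Ltr}
Let $b$ be admissible and $\varphi\in C_c^\infty([0,T]\times\Omega)$. Let $\Gamma\in C^1(\R)$ with $\Gamma$ and $\Gamma'$ bounded. For fixed $\ell$, as $h\to0$,
\begin{multline}\label{tr}
\Big|\int_{Q_T}\varphi\Big(b^\leftarrow\Gamma'(\widetilde\chi)\,\partial_t\widetilde\chi+b\,\Gamma'(\chi_0)\,\cu\cdot\nabla\chi_0\Big)\Big|\\
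\le C\|\Gamma\|_{L^\infty}\Big(\big\||b|+|\vr b'|\big\|_{L^\infty L^2}+\|\cD_b\|_{L^1(Q_T)}\Big)+o(1),
\end{multline}
where $C$ does not depend on $b$, $\Gamma$ or $\ell$.
\end{Lemma}

\begin{proof}
Call a term \emph{harmless} if it is bounded by the right side of \eqref{tr}. Multiply \eqref{ren} at level $k$ by $\Delta t\,\varphi(t_k)\Gamma(\chi^k)$, integrate over $\Omega$ and sum over $k$. The terms with $\dv_hu$ and $\cD_b$ are harmless.

Summation by parts turns the term with $D_tb$ into
\[
\Big[\int_\Omega b\varphi\Gamma(\chi)\Big]_0^T-\int_{Q_T}b^\leftarrow\,\partial_t\big(\varphi\Gamma(\widetilde\chi)\big).
\]
This identity is exact. Up to harmless terms it equals $-\int\varphi b^\leftarrow\Gamma'(\widetilde\chi)\partial_t\widetilde\chi$.

In the convective term, replace $\Gamma(\chi)$ by $\Gamma(\chi_0)$. Since $|\chi-\chi_0|\le hZ$, the error is $\lesssim\int|\varphi(t_k)|\ep_bZ$ by \eqref{eb}. For $\Phi=\varphi(t_k)\Gamma(\chi_0)$, the two identities \eqref{rep} give
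\[
\int_\Omega\Dv_hJ^b\,\Phi=-\int_\Omega(\mathbf J^b+z\Dv_hJ^b)\cdot\nabla\Phi=-\int_\Omega b\hu\cdot\nabla\Phi+O\Big(\int_\Omega\ep_b|\nabla\Phi|\Big).
\]
The terms with $\nabla\varphi$ are harmless. Replacing $\hu$ by $\cu$ costs $\int\fg Z$, and replacing $\varphi(t_k)$ by $\varphi(t)$ costs $O(\Delta t)$.

On the support of $\varphi$, \eqref{e5} gives $\ep_b\lesssim\fg+(1+|\cu|)\jmp b$. So all remaining errors are bounded by a multiple of
\[
\|\fg\|_{L^2}\|Z\|_{L^2}+\|\jmp b\|_{L^{q'}}\|(1+|\cu|)Z\|_{L^q}.
\]
This tends to zero by Lemma \ref{LZb} and \eqref{e4}, because $b$ is bounded.
\end{proof}

\subsection{Equi-integrability of the pressure}

\begin{Lemma}\label{Lp}
The sequence $p_h(\vr)$ is equi-integrable on $(0,T)\times O$ for every $O\Subset\Omega$. In case {\rm(A)} it is equi-integrable on $Q_T$.
\end{Lemma}

\begin{proof}
We estimate $\eta^2p_h$ on three sets.

First, multiply \eqref{psi} by $\eta|\widetilde\psi|^\theta$. Here $\theta>0$ is so small that $1+\theta$ and $\theta q'$ are at most $2\gamma/(\gamma+1)$. The first term is an exact time derivative. Hence $\int_{Q_T}\eta^2p_h|\widetilde\psi|^\theta\lesssim1$, and so
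\begin{equation}\label{p1}
\int_{\{|\widetilde\psi|>W\}}\eta^2p_h\lesssim W^{-\theta}.
\end{equation}

Second, if $\vr\ge1$ and $\vr^\leftarrow<\vr/2$, then $E_{H_h}(\vr^\leftarrow|\vr)\gtrsim\vr^\gamma+\delta\vr^2\gtrsim p_h$. By \eqref{e1},
\begin{equation}\label{p2}
\int_{\{\vr\ge1,\ \vr^\leftarrow<\vr/2\}}p_h\lesssim\Delta t .
\end{equation}

Third, let $b_n(y)=y/(n+y)$. Then $yb_n'\le b_n$ and $\|b_n(\vr)\|_{L^\infty L^s}\lesssim n^{-1/s}$ for $1\le s<\infty$. Also $\|\cD_{b_n}\|_{L^1}\lesssim1/n$ by \eqref{e2}. Apply Lemma \ref{Ltr} with $b=b_n$, $\Gamma=\arctan$, $\varphi=\eta$ and $\ell=\infty$, and insert \eqref{psi}. Since $R$ and $\cu\cdot\nabla\psi_0$ are bounded in $L^q$,
\begin{equation}\label{p3}
\limsup_{h\to0}\int_{Q_T}\frac{\eta^2p_h\,b_n(\vr^\leftarrow)}{1+\widetilde\psi^2}\lesssim n^{-1/q'} .
\end{equation}

We have $b_n(\vr^\leftarrow)\ge1/3$ if $\vr^\leftarrow\ge n/2$. Therefore \eqref{p1}--\eqref{p3} give
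\[
\limsup_{h\to0}\int_{\{\vr>n\}}\eta^2p_h\lesssim W^{-\theta}+(1+W^2)n^{-1/q'} .
\]
Let $n\to\infty$ and then $W\to\infty$. This proves the local claim.

In case (A), let $S_\ep$ be the set of points of $\Omega$ within distance $\ep$ of $\partial\Omega$. Let $\phi\in W_0^{1,q'}(\Omega)$ be the Bogovskii solution of $\dv\phi=1_{S_\ep}-|S_\ep|/|\Omega|$, where $q'>3$. Integrate \eqref{mv} in time, and use \eqref{mom} with $\eta=1_\Omega$. This gives $\int_0^T\!\int_{S_\ep}p_h\lesssim|S_\ep|^{1/q'}$, which completes the proof.
\end{proof}

Since $\delta\vr^2\to0$ in measure, it follows that $\delta\vr^2\to0$ in $L^1$ on the same sets.

\section{Convergence}\label{S8}

\subsection{Weak limits, continuity equation}

We pass to subsequences without mention. Bars denote weak limits; only countably many functions $b$ will be used. By \eqref{e1}, \eqref{e5} and \eqref{A1},
\[
\vr\rightharpoonup^*\rr\ \text{in }L^\infty L^\gamma,\quad\cu\rightharpoonup\uu\ \text{in }L^2H^1,\quad v\rightharpoonup\vv\ \text{in }L^2L^6,\quad\nabla_hv\rightharpoonup\nabla\vv\ \text{in }L^2(Q_T).
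\]
The field $\vv=\uu-\uu_B$ vanishes outside $\Omega$, so it belongs to $L^2H_0^1(\Omega)$.

Let $g$ be $\vr$, a component of $m$, or $b(\vr)$ with $b$ admissible. By \eqref{cv} and \eqref{mv}, $g-\dv(gz)$ is bounded in $BV(0,T;H^{-3}(\Omega))$. It is therefore precompact in $L^2H^{-4}(\Omega)$, and $\dv(gz)\to0$ in that space. Moreover, $\eta g$ is bounded in $L^2H^{-1+\alpha}$; for $g=\vr$ we use $\gamma>6/5$. By interpolation,
\begin{equation}\label{str}
\eta g\to\eta\Ov g\quad\text{in }L^2H^{-1}\text{ for every cut-off }\eta .
\end{equation}
Since $g(\hu-\cu)\to0$ in $L^1$ by \eqref{e6}, we can pair \eqref{str} with $\cu$. This gives $\Ov m=\rr\uu$ and $\Ov{b\hu}=\Ov b\,\uu$. By weak lower semicontinuity, $\rr|\uu|^2\in L^\infty L^1$.

Let $\rr|_{\Gout}$ be the weak limit of the boundary values of $\vr$ in $L^\gamma(\uu_B\cdot n\,dS\,dt)$. We have $P\varphi\to\varphi$ uniformly for Lipschitz $\varphi$, and $\uu_B\cdot n$ has one sign on each boundary face. So Lemma \ref{Lc} with $b={\rm id}$ yields the continuity equation of Definition \ref{DD1alias}.\footnote{That is, item 2 of Definition \ref{D}.}\label{DD1alias} The weak continuity in time follows from the equation.

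For admissible $b$, let the measure $\mathfrak d_b$ on $[0,T]\times\Ov\Omega$ be the weak-$*$ limit of $\cD_b$. It is nonnegative if $b$ is convex. Lemma \ref{Lc} gives
\begin{multline}\label{lim}
\int_{Q_T}\Ov b\,(\partial_t\Phi+\uu\cdot\nabla\Phi)+\int_\Omega b(\rr_0)\Phi(0)+\int_0^T\!\!\int_{\Gin}b(\rr_B)|\uu_B\cdot n|\Phi\\
=\int_{Q_T}\Ov{(\vr b'-b)\dv_hu}\;\Phi+\int\Phi\,d\mathfrak d_b
\end{multline}
for all Lipschitz $\Phi$ vanishing at $t=T$ and on $\Gout$.

\subsection{Momentum equation}

By \eqref{str} and \eqref{e6}, $\int_{Q_T}\varphi m_i\hu_j$ converges to the $H^{-1}$--$H^1$ pairing of $\varphi\rr\uu_i$ with $\uu_j$, for every $\varphi\in C_c^\infty(Q_T)$. This pairing equals $\int_{Q_T}\varphi\rr\uu_i\uu_j$; we argue as in \cite{LZ}. For a bounded function in place of $\uu_j$, the equality follows by mollification and dominated convergence. The truncations of $\uu_j$ converge to $\uu_j$ in $L^2H^1$, and $\rr|\uu|^2$ is integrable. So the equality extends to $\uu_j$. In view of \eqref{mom},
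\begin{equation}\label{conv}
m\otimes\hu\rightharpoonup\rr\uu\otimes\uu\quad\text{in }L^q((0,T)\times O),\quad O\Subset\Omega,
\end{equation}
and we may take $O=\Omega$ in case (A).

Lemmas \ref{Lm} and \ref{Lp} now give the momentum equation of Definition \ref{D}, with $\Ov{p(\vr)}\in L^\infty L^1$ in place of $p(\rr)$. It remains to prove strong convergence of the density.

\subsection{Effective viscous flux}

\begin{Lemma}\label{Levf}
For admissible $b$,
\begin{equation}\label{evf}
\Ov{p\,b}-\Ov p\;\Ov b=(2\mu+\lambda)\big(\Ov{b\dv_hu}-\Ov b\dv\uu\big)\quad\text{a.e. in }Q_T .
\end{equation}
\end{Lemma}

\begin{proof}
Let $F=\eta(p_h-(2\mu+\lambda)\dv_hu)$, which is equi-integrable, and let $\varphi\in C_c^\infty(Q_T)$. It suffices to prove
\begin{equation}\label{high}
\lim_{\ell\to0}\limsup_{h\to0}\Big|\int_{Q_T}\varphi b\,\cH_\ell F\Big|=0 .
\end{equation}
Indeed, by \eqref{str} the bounded sequence $[\varphi b]_\ell$ converges in measure for fixed $\ell$. Hence $\int\varphi b[F]_\ell\to\int[\varphi\Ov b]_\ell\Ov F$. Letting $\ell\to0$ and using \eqref{high}, we get $\Ov{bF}=\Ov b\,\Ov F$, which is \eqref{evf}.

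\emph{Step 1: The viscous term.} We have $\cR:(\eta\nabla\cu)=\dv(\eta\cu)-\cR:(\cu\otimes\nabla\eta)$. By \eqref{A1} and \eqref{A3}, $\eta(\nabla_hu-\nabla\cu)$ is bounded in $L^2L^2$ and is $O(h)$ in $L^2H^{-1}$. Therefore
\[
\cR:\big(\eta\bS(\nabla_hu)\big)=(2\mu+\lambda)\eta\dv_hu+X+Y,
\]
where $\|Y\|_{L^2H^1}+\|X\|_{L^2L^2}\lesssim1$ and $\|X\|_{L^2H^{-1}}\lesssim h$. Split $b=[b]_h+(b-[b]_h)$, and use \eqref{A2} and \eqref{e4}:
\begin{equation}\label{nonconf}
\Big|\int_{Q_T}\varphi b\,\cH_\ell X\Big|\lesssim h+\|\jmp b\|_{L^2(Q_T)}\to0 .
\end{equation}

\emph{Step 2: The equation for $\chi$.} We have $\cu\cdot\nabla\chi_0=\sum_{i,j}\cu_i(\cK_\ell)_{ij}(\eta m_j)$. So \eqref{psi} and Step 1 give
\begin{equation}\label{chi}
\partial_t\widetilde\chi+\cu\cdot\nabla\chi_0=-\cH_\ell F+\cH_\ell X+R_\ell,
\end{equation}
where
\[
R_\ell=\sum_{i,j}[\cu_i,(\cK_\ell)_{ij}](\eta m_j)+\cK_\ell:\big(\eta m\otimes(\cu-\hu)-\eta\bE\big)+\cH_\ell\big(Y+\Delta^{-1}\dv(\bT\nabla\eta)\big).
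\]
The first term is $O(\ell^{\alpha/8})$ in $L^1(Q_T)$ by Lemma \ref{Lcom}. The second tends to zero with $h$ in some $L^s$, $s>1$, by \eqref{e6}, \eqref{Eb} and \eqref{mom}. The third is $O(\ell^{1/2})$ in $L^1(Q_T)$, because the kernel of $\Delta^{-1}\dv$ lies in $W^{1/2,1}_{\rm loc}$. Thus
\begin{equation}\label{Rl}
\limsup_{h\to0}\|R_\ell\|_{L^1(Q_T)}\lesssim\ell^{\alpha/8}.
\end{equation}

\emph{Step 3: Truncation.} The functions $\partial_t\widetilde\chi=\cH_\ell(R-\eta p_h)$ and $\cu\cdot\nabla\chi_0$ are equi-integrable on $Q_T$, uniformly in $h$ and $\ell$. This follows from Lemmas \ref{Lp} and \ref{LZb}. Moreover,
\[
\|\widetilde\chi\|_{L^1(Q_T)}+\|\chi_0\|_{L^1(Q_T)}\lesssim\ell+h .
\]
Use Lemma \ref{Ltr} with $\Gamma(s)=\ep\arctan(s/\ep)$. Then $|\Gamma|\le2\ep$ and $0\le1-\Gamma'(s)\le\min\{1,|s|/\ep\}$.

By equi-integrability, $\Gamma'$ may be replaced by $1$ in \eqref{tr}, with an error that vanishes as $h\to0$ and then $\ell\to0$. By \eqref{e4}, $b^\leftarrow$ may likewise be replaced by $b$. Hence
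\[
\limsup_{\ell\to0}\limsup_{h\to0}\Big|\int_{Q_T}\varphi b\,(\partial_t\widetilde\chi+\cu\cdot\nabla\chi_0)\Big|\lesssim\ep .
\]
Since $\ep$ is arbitrary, \eqref{nonconf}--\eqref{Rl} give \eqref{high}.
\end{proof}

\subsection{Strong convergence of density}

Let $\mathcal Y=\mathcal Y_{t,x}$ be the Young measure of $\vr$. Its mean is $\rr$; let $\mathcal V\in[0,\infty]$ be its variance. By Lemma \ref{Lp}, the left side of \eqref{evf} equals
\begin{equation}\label{cov}
\tfrac12\iint\big(p(y)-p(y')\big)\big(b(y)-b(y')\big)\,d\mathcal Y(y)\,d\mathcal Y(y').
\end{equation}
It is nonnegative if $b$ is nondecreasing.

\emph{Step 1: The variance is integrable.} The function $T_n(y)=ny/(n+y)$ is admissible, concave, increasing and $1$-Lipschitz. Also $|p(y)-p(y')|\gtrsim|y-y'|^\gamma$. So by Jensen's inequality, \eqref{cov} with $b=T_n$ is $\gtrsim\Ov{|T_n-\Ov{T_n}|^{\gamma+1}}$. Integrating \eqref{evf}, we get
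\[
\int_{Q_T}\Ov{|T_n-\Ov{T_n}|^{\gamma+1}}\lesssim\Big(\int_{Q_T}\Ov{|T_n-\Ov{T_n}|^2}\Big)^{1/2}.
\]
Both sides are finite and $\gamma+1>2$, so both are bounded uniformly in $n$. Fatou's lemma gives $\mathcal V\in L^1(Q_T)$.

\emph{Step 2: An inequality for the defect.} For integers $j\ge2$ put
\[
B(y)=B_j(y)=y\log\frac{y+1/j}{y+j},\qquad\Theta(y)=\Theta_j(y)=yB'-B=\frac{y^2}{y+1/j}-\frac{y^2}{y+j}.
\]
These functions are admissible, and
\[
B''(y)=\frac{y+2/j}{(y+1/j)^2}-\frac{y+2j}{(y+j)^2}
\]
is positive and increasing in $j$. Consequently $B'\le0$ and $0\le\Theta'=yB''\le1$. Also $0\le\Theta_j(y)\le y$, and $\Theta_j(y)\to y$ as $j\to\infty$.

Fix $j$ and $n$. Put
\[
b=B\circ T_n,\qquad\rr_n=\Ov{T_n},\qquad Y_n=T_n-yT_n'=\frac{y}{n+y}\,T_n .
\]
The function $b$ is admissible and convex, and $yb'-b=\Theta(T_n)-B'(T_n)Y_n$. By Jensen's inequality, the bounded function
\[
\mathcal Z:=\Ov b-B(\rr_n)
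\]
is nonnegative. By \eqref{e2}, the total variation $d_n$ of $\mathfrak d_{T_n}$ tends to zero. Indeed, $|T_n''|=2n^2(n+y)^{-3}$, and it suffices to distinguish $y\le\sqrt n$ from $y>\sqrt n$.

Renormalize equation \eqref{lim} for $T_n$ by means of Lemma \ref{LDL}, and subtract the result from \eqref{lim} for $b$. Use the test function $\vartheta\Phi_\ep$, where
\[
\vartheta=T-t,\qquad\Phi_\ep=\min\{1,{\rm dist}(x,\partial\Omega)/\ep\}.
\]
This is allowed by approximation, since $\Phi_\ep$ is Lipschitz and vanishes on $\partial\Omega$. The initial terms cancel, and $\mathfrak d_b\ge0$. By \eqref{evf} for the increasing function $\Theta\circ T_n$, we have $\Ov{\Theta(T_n)\dv_hu}\ge\Ov{\Theta(T_n)}\dv\uu$. We obtain
\begin{equation}\label{def}
\int_{Q_T}\mathcal Z\Phi_\ep\le\int_{Q_T}\vartheta\mathcal Z\,\uu\cdot\nabla\Phi_\ep
+T\int_{Q_T}\big|\Theta(\rr_n)-\Ov{\Theta(T_n)}\big||\dv\uu|+C_j(d_n+I_n),
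\end{equation}
where
\[
I_n^2=\int_{Q_T}\Ov{B'(T_n)^2Y_n^2}+B'(\rr_n)^2\,\Ov{Y_n^2}.
\]
We have $|B'(y)|\le C_j/(1+y)$ and $\Ov{Y_n^2}\le\Ov{T_n^2}\le\rr_n^2+\mathcal V$. So the integrand is at most $C_j(1+\mathcal V)$. It tends to zero wherever $\mathcal V<\infty$, because $Y_n(y)\le y$ and $Y_n(y)\to0$. Hence $I_n\to0$.

\emph{Step 3: The boundary layer.} We claim that
\begin{equation}\label{layer}
\limsup_{\ep\to0}\int_{Q_T}\vartheta\mathcal Z\,\uu\cdot\nabla\Phi_\ep\le C_jd_n .
\end{equation}
By Hardy's inequality, $\int_{Q_T}|\vv||\nabla\Phi_\ep|\to0$. So $\uu$ may be replaced by $\uu_B$. Since $\Omega$ is polyhedral, the measures $\max\{\uu_B\cdot\nabla\Phi_\ep,0\}\,dx$ converge weakly-$*$ to $|\uu_B\cdot n|\,dS$ on $\Gin$.

Let $\varphi\in C^1(\Ov\Omega)$ have a support which meets $\partial\Omega$ in a compact subset of $\Gin$. Take $\Phi=\vartheta\varphi(1-\Phi_\ep)$ in \eqref{lim}. For every admissible $g$ this gives
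\begin{equation}\label{trace}
\lim_{\ep\to0}\int_{Q_T}\vartheta\varphi\,\big(\Ov g-g(\rr_B)\big)\,\uu_B\cdot\nabla\Phi_\ep=-\int_{[0,T]\times\partial\Omega}\vartheta\varphi\,d\mathfrak d_g .
\end{equation}

Now let $0\le\varphi\le1$. For small $\ep$ we have $\varphi\,\uu_B\cdot\nabla\Phi_\ep\ge0$. By convexity of $B$,
\[
\mathcal Z\le\big(\Ov b-b(\rr_B)\big)-B'(T_n(\rr_B))\big(\Ov{T_n}-T_n(\rr_B)\big).
\]
Apply \eqref{trace} to $g=b$, for which $\mathfrak d_b\ge0$. Apply it also to $g=T_n$, with $\varphi B'(T_n(\rr_B))$ in place of $\varphi$. It follows that
\[
\limsup_{\ep\to0}\int_{Q_T}\vartheta\varphi\mathcal Z\,\uu_B\cdot\nabla\Phi_\ep\le C_jd_n .
\]
Since $0\le\mathcal Z\le C_j$, the corresponding upper limit with $1-\varphi$ is at most $C_j\int_{\Gin}(1-\varphi)|\uu_B\cdot n|$. This can be made arbitrarily small, which proves \eqref{layer}.

\emph{Step 4: Conclusion.} Let $\ep\to0$ and then $n\to\infty$ in \eqref{def}. Since $\rr_n\to\rr$ a.e., we get
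\[
\int_{Q_T}\big(\Ov{B_j}-B_j(\rr)\big)\le T\int_{Q_T}\big|\Theta_j(\rr)-\Ov{\Theta_j}\big||\dv\uu| .
\]
The function $|\Theta_j(\rr)-\Ov{\Theta_j}|$ is bounded by $\mathcal V^{1/2}\in L^2$, and it tends to zero a.e. So the right side vanishes as $j\to\infty$. The left side is nonnegative and nondecreasing in $j$, because $B_j''$ increases. Hence it is zero for $j=2$.

By strict convexity of $B_2$, the measure $\mathcal Y$ is a Dirac mass a.e., so $\vr\to\rr$ in measure. Lemma \ref{Lp} then gives
\begin{equation}\label{final}
\vr^\gamma\to\rr^\gamma,\quad p_h(\vr)\to p(\rr),\quad H_h(\vr)\to H(\rr)\quad\text{in }L^1((0,T)\times O),
\end{equation}
with $O=\Omega$ in case (A). In particular, the momentum equation holds with the pressure $p(\rr)$. Finally, $\sqrt\vr\,\hu\rightharpoonup\sqrt\rr\,\uu$ in $L^2$, and the norms on $(0,T)\times O$ converge by \eqref{conv}. So this convergence is strong there.

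\subsection{Limit in the energy balance}

Let $\mathbb A_h=\vr\hv\otimes\hv+p_h\bI\ge0$. By \eqref{pres} there is a constant $c_p$ with $\tr\mathbb A_h\le c_pe_h+C$. By \eqref{conv} and \eqref{final}, the weak-$*$ limits of $e_h$ and $\mathbb A_h$ in $L^\infty(0,T;\mathcal M(\Ov\Omega))$ are
\[
\tfrac12\rr|\vv|^2+H(\rr)+\mathfrak e\qquad\text{and}\qquad\rr\vv\otimes\vv+p(\rr)\bI+\mathfrak A .
\]
Here $\mathfrak e\ge0$ and $\mathfrak A\ge0$ are supported on $\partial\Omega$, and $\tr\mathfrak A\le c_p\mathfrak e$. In case (A) both vanish. Put $\mathcal C(t)=\mathfrak e(t)(\partial\Omega)$. Then
\[
-\int\nabla\uu_B:d\mathfrak A(t)\le\Lambda\,\mathcal C(t),
\]
with $\Lambda=0$ in case (A) and $\Lambda=c_p\lambda_B$ in case (B).

Let $0\le\vartheta\in C^1[0,T]$ with $\vartheta(T)=0$. Multiply \eqref{en} at level $k$ by $\Delta t\,\vartheta(t_{k-1})$, sum over $k$, and drop $\cD_{H_h}$. The viscous and outflow terms are weakly lower semicontinuous, and $\nabla_hu_B\to\nabla\uu_B$ uniformly. In the limit,
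\[
-\int_0^T\vartheta'(\mathcal E+\mathcal C)+\int_0^T\vartheta\,\mathcal W\le\vartheta(0)\mathcal E_0+\Lambda\int_0^T\vartheta\,\mathcal C .
\]
Choose $\vartheta=e^{-\Lambda t}\vartheta_1$ with $\vartheta_1$ nonincreasing. Moved to the left, the terms with $\mathcal C$ add up to $-\int e^{-\Lambda t}\vartheta_1'\,\mathcal C\ge0$, so they can be dropped. Letting $\vartheta_1$ approach $1_{[0,\tau)}$ gives \eqref{EI} for a.a.\ $\tau$. This completes the proof of Theorem \ref{T}.\qed

\section{Appendix: Numerical and analytical tools}

\subsection{Tools from numerical analysis}

The following facts are standard; see \cite{CR}, \cite{FKP} and the appendix of \cite{KN}. For $v\in V_0$, extended by zero,
\begin{equation}\label{A1}
\begin{gathered}
\|v\|_{L^6}+\|\nabla[v]_h\|_{L^2}\lesssim\|\nabla_hv\|_{L^2},\\
\|v-\hv\|_{L^2}+\|v-[v]_h\|_{L^2}+\|\nabla_hv-\nabla v\|_{H^{-1}}\lesssim h\|\nabla_hv\|_{L^2}.
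\end{gathered}
\end{equation}
The last term is the consistency error of the Crouzeix--Raviart element. For $g\in Q$, $O\Subset\Omega$ and small $h$,
\begin{equation}\label{A2}
\|g-[g]_h\|_{L^2(O)}+h\|\nabla[g]_h\|_{L^2(O)}\lesssim\|\jmp g\|_{L^2(\Omega)} .
\end{equation}
For $0\le s\le1$,
\begin{equation}\label{A3}
\|\varphi-\widehat\varphi\|_{L^2(\Omega)}\lesssim h^s\|\varphi\|_{H^s},\qquad
\|u_B-\uu_B\|_{L^\infty(\Omega)}+\|\nabla_hu_B-\nabla\uu_B\|_{L^\infty(\Omega)}\lesssim h .
\end{equation}
The inverse estimate reads $\|g\|_{L^{s_2}}\lesssim h^{3/s_2-3/s_1}\|g\|_{L^{s_1}}$ for $g\in Q$ and $s_1\le s_2$.

\subsection{Tools from analysis}

We have used Hardy's inequality $\|\vv/{\rm dist}(\cdot,\partial\Omega)\|_{L^2}\lesssim\|\nabla\vv\|_{L^2}$ on $H_0^1(\Omega)$. We have also used Bogovskii's theorem \cite[Chapter III]{Ga}: for $1<s<\infty$ and $g\in L^s(\Omega)$ of mean zero, there is $\phi\in W_0^{1,s}(\Omega)$ with $\dv\phi=g$ and $\|\phi\|_{W^{1,s}}\lesssim\|g\|_{L^s}$.

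The next estimate is of Coifman--Meyer type \cite{CM}; compare its dual form in \cite{LZ}.

\begin{Lemma}\label{Lcom}
Let $0<\alpha<1$, $q>1$ and $3(1-1/q)\le\alpha/2$. For $w\in H^1$, $g\in L^2$ and each component of $\cK_\ell$,
\[
\|[w,\cK_\ell]g\|_{L^q}\lesssim\min\{1,\ell^{\alpha/8}\}\,\|w\|_{H^1}\|g\|_{H^{-1+\alpha}} .
\]
\end{Lemma}

\begin{proof}
The symbols of $\cK_\ell$ satisfy Mikhlin's conditions uniformly in $\ell$. Let $1/s=1/q-1/2$, so that $2<s<6$.

Let $g_\nu$ be the Littlewood--Paley piece of $g$ at a dyadic frequency $\nu\ge1$. Split $w=w'+w''$ smoothly, with $w'$ containing only frequencies below $\nu/8$. By Bernstein's inequalities,
\[
\nu^{-1}\|\nabla w'\|_{L^s}+\|w''\|_{L^s}\lesssim\nu^{-1+\alpha/2}\|w\|_{H^1}.
\]
Each of the two terms of $[w'',\cK_\ell]g_\nu$ is bounded in $L^q$ by a multiple of $\|w''\|_{L^s}\|g_\nu\|_{L^2}$.

Both $g_\nu$ and $w'g_\nu$ have frequencies of size $\nu$. On such functions $\cK_\ell$ is convolution with a kernel $k$ satisfying $\int|x||k|\lesssim\nu^{-1}$. Hence
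\[
\|[w',\cK_\ell]g_\nu\|_{L^q}\lesssim\nu^{-1}\|\nabla w'\|_{L^s}\|g_\nu\|_{L^2}.
\]
Altogether, $g_\nu$ contributes $\lesssim\nu^{-\alpha/2}\|w\|_{H^1}\|g\|_{H^{-1+\alpha}}$.

For $\ell=\infty$, sum over $\nu$ and treat the frequencies $\lesssim1$ by H\"older's inequality. For $\ell<1$, sum over $\nu>\ell^{-1/4}$ only. The remaining part $g'$ of $g$ satisfies $\|g'\|_{H^1}\lesssim\ell^{-1/2}\|g\|_{H^{-1}}$. Since $\|\cK_\ell f\|_{L^a}\lesssim\ell\|\nabla f\|_{L^a}$ for $1<a<\infty$, both terms of $[w,\cK_\ell]g'$ are $\lesssim\ell^{1/2}\|w\|_{H^1}\|g\|_{H^{-1}}$ in $L^q$.
\end{proof}

\begin{Lemma}\label{LDL}
Let $g\in L^\infty(Q_T)$, $\uu\in L^2H^1$ and $f\in L^1(Q_T)$, and let $\mathfrak d$ be a finite measure on $[0,T)\times\Omega$. Suppose that $\partial_tg+\dv(g\uu)=f+\mathfrak d$ weakly in $[0,T)\times\Omega$, with initial value $g_0\in L^\infty(\Omega)$. If $B\in C^1$ has bounded derivative, then
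\[
\partial_tB(g)+\dv(B(g)\uu)+(gB'(g)-B(g))\dv\uu=B'(g)f+\mathfrak d'
\]
in the same sense, with initial value $B(g_0)$. The total variation of $\mathfrak d'$ is at most $\|B'\|_{L^\infty}$ times that of $\mathfrak d$.
\end{Lemma}

\begin{proof}
Extend $g$ by $g_0$, and $\uu$ and $f$ by zero, to $t<0$. Mollify in space at scale $r$. By the lemma of DiPerna and Lions \cite[Lemma II.1]{DL}, $\dv([g]_r\uu)-\dv[g\uu]_r\to0$ in $L^1_{\rm loc}$. For each $x$, the function $t\mapsto[g]_r(t,x)$ has bounded variation. The chain rule for such functions gives the stated equation for $[g]_r$, up to the commutator, with a measure dominated by $\|B'\|_{L^\infty}[|\mathfrak d|]_r$. Let $r\to0$.
\end{proof}

\end{document}
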